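\documentclass[reqno]{amsart}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}

\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Nm}{\mathcal{N}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{On square-free divisors of Lucas and Lehmer numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the greatest square-free factor of the $n$-th term of a Lucas sequence, a Lehmer sequence or any non-degenerate binary recurrence sequence exceeds $\exp(Cn^{1/6})$ for large $n$. Earlier estimates were of the form $\exp(n^{o(1)})$. We also prove a polynomial form of the $abc$ inequality, in which $\log c$ is bounded by a power of the logarithm of the radical, for triples $a+b=c$ where $ab$ has a bounded number of prime factors and $c$ is unrestricted.
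\end{abstract}

\keywords{greatest square-free factor, recurrence sequences, Lucas numbers, $abc$ conjecture}

\maketitle

\section{Introduction}

Let $\alpha$ and $\beta$ be complex numbers whose quotient is not a root of unity and for which $(\alpha+\beta)^2$ and $\alpha\beta$ are coprime non-zero integers. The Lehmer number $\tilde u_n$ is the quotient of $\alpha^n-\beta^n$ by $\alpha-\beta$ or by $\alpha^2-\beta^2$, according as $n$ is odd or even. When $\alpha+\beta$ is an integer it divides the Lucas number $(\alpha^n-\beta^n)/(\alpha-\beta)$. For $n>2$ it is divisible by the integer $\Phi_n(\alpha,\beta)$, where $\Phi_n$ is the $n$-th homogeneous cyclotomic polynomial.

For a non-zero integer $A$ write $P(A)$ for the greatest prime factor of $A$ and $Q(A)$ for the product of the distinct primes dividing $A$. In 2013 Stewart \cite{St2} proved that
$$
P(\Phi_n(\alpha,\beta))>n\exp(\log n/104\log\log n)
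$$
for large $n$, and so settled a conjecture of Erd\H{o}s. Recently Jaswal \cite{Ja} obtained the lower bound $n^{3/2-\varepsilon}$ for almost all $n$. Both arguments show that $\Phi_n(\alpha,\beta)$ cannot be made up of high powers of a few primes which are not much larger than $n$. The underlying question is whether it can be made up of high powers of a few primes of any size, and this is the problem of estimating $Q(\tilde u_n)$ from below.

The $abc$ conjecture implies that $Q(\tilde u_n)$ grows exponentially, see Ribenboim and Walsh \cite{RW} for the case of binary recurrences. Far less has been proved. In 1983 Stewart \cite{St1} showed that, for large $n$,
\begin{equation}\label{eq1}
\log Q(\tilde u_n)>C(\log n)^2/\log\log n,
\end{equation}
where $C$ is positive. His estimate improves when $n$ has many divisors, but it is always of the form $n^{o(1)}$. In the same year Shorey \cite{Sh} proved the analogue of \eqref{eq1} for all non-degenerate binary recurrence sequences. One obstacle to going further is that the estimates for linear forms in $p$-adic logarithms \cite{Yu} contain a factor close to $p$. They give no information on the power of $p$ dividing $\tilde u_n$ once $p$ exceeds $n^{1+\varepsilon}$.

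Our object is to replace the right-hand side of \eqref{eq1} by a power of $n$.

\begin{thm}\label{thm1}
Let $\alpha$ and $\beta$ be as above and let $d$, which is $1$ or $2$, be the degree of $\mathbb{Q}(\alpha/\beta)$. There are positive numbers $C_1$ and $C_2$, effectively computable in terms of the discriminant of $\mathbb{Q}(\alpha/\beta)$, such that for $n>C_1$
$$
\log Q(\tilde u_n)>C_2\,n^{1/(2d+2)}\qquad\text{and}\qquad
\log Q(\Phi_n(\alpha,\beta))>C_2\,\frac{\varphi(n)}{n}\,n^{1/(2d+2)}.
$$
\end{thm}

In particular, if $a$ and $b$ are integers with $a>b>0$ then
$$
Q(a^n-b^n)>\exp(C_2n^{1/4})\qquad\text{for } n>C_1,
$$
and here $C_1$ and $C_2$ are absolute constants.

The divisibility properties of Lehmer numbers are not essential. Let $(u_n)_{n=0}^\infty$ be a sequence of integers with $u_n=ru_{n-1}+su_{n-2}$, where $r$ and $s$ are integers and $r^2+4s\neq0$. Then $u_n=a\alpha^n+b\beta^n$, where $\alpha$ and $\beta$ now denote the roots of $x^2-rx-s$ and $a$ and $b$ lie in $\mathbb{Q}(\alpha)$. The sequence is called non-degenerate if $ab\alpha\beta\neq0$ and $\alpha/\beta$ is not a root of unity.

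\begin{thm}\label{thm2}
Let $(u_n)_{n=0}^\infty$ be a non-degenerate binary recurrence sequence. There are positive numbers $C_3$ and $C_4$, effectively computable in terms of the sequence, such that for $n>C_3$
$$
Q(u_n)>\exp(C_4n^{1/6}).
$$
\end{thm}

These theorems are instances of an inequality of $abc$ type. Let $a$, $b$ and $c$ be coprime positive integers with $a+b=c$ and put $G=Q(abc)$. The $abc$ conjecture predicts that $\log c\leq(1+o(1))\log G$. We leave aside the disputed claims based on inter-universal Teichm\"uller theory. In 1986 Stewart and Tijdeman \cite{ST} bounded $\log c$ by a power of $G$, and in 2001 Stewart and Yu \cite{SY} proved that $\log c\ll G^{1/3}(\log G)^3$. Better estimates are available when one summand is much smaller than $c$, see Pasten \cite{P1}. In 2026 Zhang \cite{Z} proposed a proof that $\log c\ll_\varepsilon G^\varepsilon$ for all triples, and Pasten \cite{P2}, starting from Zhang's ideas, showed that $\log c\leq G^{C/\log\log G}$. Our next result gives a power of $\log G$, provided that $a$ and $b$ are composed of few integers.

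\begin{thm}\label{thm3}
There is an effectively computable absolute constant $C_5$ with the following property. Let $a$, $b$ and $c$ be coprime positive integers with $a+b=c$. Suppose that $a$ and $b$ are products of non-negative powers of integers $x_1,\dots,x_k$, each larger than $1$. Then
$$
\log c<C_5^{\,k}\,\log x_1\cdots\log x_k\,(\log Q(c))^4 .
$$
\end{thm}

Taking the $x_i$ to be the $\omega(ab)$ primes which divide $ab$ we find that, for $c>2$,
$$
\log c<(C_5\log G)^{\omega(ab)+4}.
$$
Similarly, if $x$, $y$ and $z$ are coprime integers larger than $1$ and $x^p+y^q=z^r$ with positive integer exponents then
$$
\log z^r<C_5^2\,\log x\,\log y\,(\log z)^4 .
$$
Thus the exponents in the Fermat--Catalan equation are bounded by a polynomial in the logarithms of the bases.

Our estimates fall short of what is conjectured. The $abc$ conjecture would allow $n$ in place of $n^{1/4}$ and $n^{1/6}$. Further, Theorem 3 is polynomial in $\log G$ only when $k$ is bounded.

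All three theorems are deduced from Lemma 6, which concerns an element $z$ of a finitely generated subgroup of the multiplicative group of a number field. As in \cite{St2} we introduce a large number $m$ of auxiliary terms. They are chosen by the device of Zhang and Pasten; we know \cite{Z} only through the account in \cite{P2}. Suppose that a high power of a prime divides $z-1$. We approximate fractional powers of $z$ by elements of the group, as in the work of Bombieri and Cohen \cite{BC}. By the pigeonhole principle $m$ of these elements become congruent modulo a low power of the prime once they are multiplied by integers somewhat smaller than the modulus. An interpolation determinant, in the sense of Laurent \cite{La}, then limits how much smaller these integers can be.

In \cite[Lemma 3.1]{P2} the determinant has two families of rows, one exponentially larger than the other. This leads to an error term of order $m2^m$, which forces $m$ to be very small. The new ingredient here is Lemma 5, in which the corresponding term is $\log m+5$. We use two families of rows of the same size. The resulting determinant has a much larger degree in $z$, but it is divisible by a power of $z-1$ which accounts for all except a fraction $1/(m+1)$ of that degree. To show that it does not vanish we use the semistability of a vector bundle on a curve. Semistability was brought into Diophantine approximation by Faltings and W\"ustholz \cite{FW}. Our bundle is modelled on those attached to hypergeometric equations with interlacing exponents \cite{BH}, and the shape of Lemma 5 was suggested by the arithmetic form of Bogomolov's inequality \cite{Mo}, although no result of these three papers is needed.

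\section{Preliminary lemmas}

For a real number $y$ let $\|y\|$ denote the distance from $y$ to the nearest integer. Throughout \S2 and \S3 we fix an integer $m\geq2$, a rational number $w$, and rational numbers $\lambda_1,\dots,\lambda_m$ in $[0,1)$ such that
\begin{equation}\label{eq2}
0<w\leq 1/m\qquad\text{and}\qquad \|\lambda_i-\lambda_j\|\geq 2w/m\quad\text{for } i\neq j.
\end{equation}
The letter $N$ denotes a large positive integer. The constants implied by the symbol $O$ may depend on any of the other data but not on $N$.

Let $\mathcal{I}$ be the set of $m$-tuples $\nu=(\nu_1,\dots,\nu_m)$ of non-negative integers with sum $N$. We write $X^\nu=X_1^{\nu_1}\cdots X_m^{\nu_m}$ and $\nu!=\nu_1!\cdots\nu_m!$. For an integer $\ell$ we define the \emph{weight} of the monomial $Z^\ell X^\nu$, of whatever degree, to be $\ell+\lambda_1\nu_1+\cdots+\lambda_m\nu_m$. Put
$$
T=|\mathcal{I}|=\binom{N+m-1}{m-1}\qquad\text{and}\qquad \kappa=\frac{TN^2}{m(m+1)}.
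$$
The sums of $\nu_1\nu_2$ and of $\binom{\nu_1}{2}$ over $\mathcal{I}$ are both equal to the coefficient of $y^N$ in $y^2(1-y)^{-m-2}$, which is $TN(N-1)/(m(m+1))$. Hence
\begin{equation}\label{eq3}
\sum_{\mathcal{I}}\nu_1=\frac{TN}{m},\qquad
\sum_{\mathcal{I}}\nu_1\nu_2=\kappa+O(TN),\qquad
\sum_{\mathcal{I}}\nu_1^2=2\kappa+O(TN).
\end{equation}

Let $\mathcal{R}$ be the set of pairs $(r,\mu)$ with $\mu$ in $\mathcal{I}$ and $r$ an integer satisfying $0\leq r<w\mu_1$. Put
$$
R=|\mathcal{R}|,\qquad E_i=\sum_{(r,\mu)\in\mathcal{R}}\mu_i,\qquad D=E_1-E_2.
$$
By symmetry $E_2=\cdots=E_m$, and so
\begin{equation}\label{eq4}
RN-mE_2=D.
\end{equation}
It follows from \eqref{eq3} that
\begin{equation}\label{eq5}
\begin{gathered}
R=wTN/m+O(T),\qquad E_1=2w\kappa+O(TN),\qquad E_2=w\kappa+O(TN),\\
D=w\kappa+O(TN),\qquad \sum_{(r,\mu)\in\mathcal{R}}r=w^2\kappa+O(TN).
\end{gathered}
\end{equation}

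Let $\mathbb{F}$ be a field of characteristic zero, let $z$ be a non-zero element of $\mathbb{F}$ and let $x=(x_1,\dots,x_m)$ be a point of $\mathbb{F}^m$ with non-zero coordinates. We say that a basis $Y=(Y_1,\dots,Y_m)$ of the linear forms in $X_1,\dots,X_m$ is \emph{adapted} to $x$ if $Y_2,\dots,Y_m$ vanish at $x$. A form $F$ of degree $N$ in $X_1,\dots,X_m$ with coefficients in $\mathbb{F}[Z,Z^{-1}]$ has an expansion
$$
F=\sum_{r\geq0}\ \sum_{\mu\in\mathcal{I}}c_{r,\mu}\,(Z/z-1)^r\,Y^\mu .
$$
We call the vector of the $c_{r,\mu}$ with $(r,\mu)$ in $\mathcal{R}$ the \emph{jet} of $F$ at $(z,x)$ with respect to $Y$. If no basis is mentioned we use the standard one,
$$
Y_1=X_1/x_1,\qquad Y_i=X_i/x_i-X_1/x_1\quad\text{for } i=2,\dots,m.
$$
The $(r,\mu)$ entry of the jet of $Z^\ell X^\nu$ at $(z,x)$ is then
\begin{equation}\label{eq6}
z^\ell x^\nu\binom{\ell}{r}\binom{\nu_2}{\mu_2}\cdots\binom{\nu_m}{\mu_m}.
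\end{equation}
We write $\one$ for the point $(1,\dots,1)$.

We first record the effect of a change of basis.

\begin{lem}\label{lem1}
Let $Y$ and $Y'$ be bases adapted to $x$. Put $\gamma=Y'_1(x)/Y_1(x)$ and let $\gamma_0$ be the determinant of $Y'$ with respect to $Y$. The jet of $F$ with respect to $Y$ is obtained from its jet with respect to $Y'$ by applying a matrix which is independent of $F$ and has determinant $\gamma^D\gamma_0^{E_2}$.
\end{lem}

\begin{proof}
The forms $Y'_2,\dots,Y'_m$ are obtained from $Y_2,\dots,Y_m$ by a matrix $A$ of determinant $\gamma_0/\gamma$, and $Y'_1-\gamma Y_1$ lies in their span. Thus $(Y')^\mu$ is a combination of monomials in $Y$ of degree at most $\mu_1$ in $Y_1$. Consequently the terms $(Z/z-1)^r(Y')^\mu$ with $r\geq w\mu_1$ contribute nothing to the jet with respect to $Y$, and the two jets are related by a matrix. This matrix is block triangular when the pairs $(r,\mu)$ are grouped according to $r$ and $\mu_1$. The diagonal block for $r$ and $\mu_1=j$ is $\gamma^j\Sym^{N-j}A$. By putting $A$ in triangular form over an algebraic closure we see that the determinant of $\Sym^{N-j}A$ is $\det A$ raised to the sum of $\mu_2$ over the block. The determinant is therefore $\gamma^{E_1}(\gamma_0/\gamma)^{E_2}$.
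\end{proof}

The slope of a vector bundle on a smooth projective complex curve is its degree divided by its rank. The bundle is semistable if no subbundle has larger slope. We require the following standard facts.

\begin{lem}\label{lem2}
Let $\mathcal{E}$ be a vector bundle on a smooth projective complex curve of genus $g$.
\begin{enumerate}
\item[(i)] Among the subbundles of $\mathcal{E}$ of greatest slope there is exactly one of greatest rank.
\item[(ii)] If $\mathcal{E}$ is semistable then so is $\Sym^N\mathcal{E}$, and its slope is $N$ times that of $\mathcal{E}$.
\item[(iii)] If $\mathcal{E}$ is semistable of slope greater than $2g-2$ then $H^1(\mathcal{E})=0$.
\end{enumerate}
\end{lem}

\begin{proof}
For (i), which is the first step of the Harder--Narasimhan filtration, and for (ii) see \cite[\S6.4]{Lz}. In (iii) there is no non-zero map from $\mathcal{E}$ to the canonical bundle, and we apply Serre duality.
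\end{proof}

Our next result shows that jets at two points can be prescribed with very few monomials to spare. Indeed the number of monomials which occur in it is $2R+O(T)$.

\begin{lem}\label{lem3}
Let $z$ be a complex number different from $0$ and $1$ and let $x$ be a point of $\mathbb{C}^m$ with non-zero coordinates. There is a positive integer $c_0$, independent of $N$, with the following property. Put $L=\lceil 2wN/m\rceil+c_0$. Then the pairs formed by the jets at $(1,\one)$ and at $(z,x)$ of the monomials $Z^\ell X^\nu$, with $\nu$ in $\mathcal{I}$ and with weight in $[0,L]$, span $\mathbb{C}^{2R}$.
\end{lem}

\begin{proof}
Let $q$ be a common denominator for $w,\lambda_1,\dots,\lambda_m$ and let $\mathcal{C}$ be the smooth projective curve with function field
$$
\mathbb{C}\bigl(Z^{1/q},(Z-1)^{1/q},(Z-z)^{1/q}\bigr).
$$
This field is Galois over $\mathbb{C}(Z)$. Let $\Gamma$ be the Galois group and $\delta$ its order. We consider linear forms in $X_1,\dots,X_m$ whose coefficients are rational functions on $\mathcal{C}$, and we let $\Gamma$ act on the coefficients.

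Let $\mathcal{F}$ be the trivial bundle on $\mathcal{C}$ with basis $Z^{-\lambda_1}X_1,\dots,Z^{-\lambda_m}X_m$. Away from the points above $0$ and $\infty$ the forms $X_1,\dots,X_m$ also give a basis. Let $\mathcal{E}$ be the subsheaf of those forms whose value at $\one$ is divisible by $(Z-1)^w$ at every point above $1$, and whose value at $x$ is divisible by $(Z-z)^w$ at every point above $z$. If $\xi$ is $1$ or $z$, and $Y$ is adapted to $\one$ or $x$ respectively, then near a point above $\xi$ the sheaf $\mathcal{E}$ has the basis
\begin{equation}\label{eq7}
(Z-\xi)^wY_1,\ Y_2,\ \dots,\ Y_m.
\end{equation}
Both $\mathcal{E}$ and $\mathcal{F}$ are stable under $\Gamma$. The quotient $\mathcal{F}/\mathcal{E}$ has length $2w\delta$, so $\mathcal{E}$ has slope $-2w\delta/m$.

We shall show that $\mathcal{E}$ is semistable. Let $\mathcal{G}$ be the subbundle given by Lemma 2(i) and let $s$ be its rank. We must check that $\deg\mathcal{G}\leq-2w\delta s/m$. By uniqueness $\mathcal{G}$ is stable under $\Gamma$. Hence, by Galois descent, its generic fibre is spanned by an $s$-dimensional $\mathbb{C}(Z)$-space $V$ of forms with coefficients in $\mathbb{C}(Z)$. The forms in $V$ with coefficients in $\mathbb{C}[Z,Z^{-1}]$ make up a free module of rank $s$ over this ring, and it is a direct summand of the module of all such linear forms.

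The terms of such a form are multiples of monomials $Z^\ell X_i$. By \eqref{eq2} the weights of two distinct monomials of this kind differ by at least $2w/m$. For a non-zero form $f$ let $f^+$ and $f^-$ be the greatest and the least weight of its terms. Choose a basis $f_1,\dots,f_s$ of our module for which $\sum_j(f_j^+-f_j^-)$ is as small as possible. The terms of greatest weight in $f_1,\dots,f_s$ then involve distinct variables $X_i$. For suppose that those of $f_1$ and $f_2$ involve the same variable and that $f_1^+-f_1^-\geq f_2^+-f_2^-$. We could cancel the term of greatest weight in $f_1$ by subtracting a constant multiple of some $Z^\ell f_2$, and this would decrease the sum. In the same way the terms of least weight involve distinct variables.

Let $\mathcal{G}'$ be the saturation of $\mathcal{G}$ in $\mathcal{F}$. The forms $f_j$ give a basis of $\mathcal{G}'$ away from the points above $0$ and $\infty$. By the previous paragraph the forms $Z^{-f_j^-}f_j$ give a basis at the points above $0$, and the forms $Z^{-f_j^+}f_j$ give a basis at the points above $\infty$. Therefore
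$$
\deg\mathcal{G}'=-\delta\sum_{j=1}^s(f_j^+-f_j^-).
$$
If every $f_j$ has at least two terms then $\deg\mathcal{G}\leq\deg\mathcal{G}'\leq-2w\delta s/m$. Otherwise some $X_i$ lies in $V$. Since $X_i$ vanishes neither at $\one$ nor at $x$, the map from $\mathcal{G}'$ to $\mathcal{F}/\mathcal{E}$ is then surjective. Its kernel contains $\mathcal{G}$, and so
$$
\deg\mathcal{G}\leq\deg\mathcal{G}'-2w\delta\leq-2w\delta\leq-2w\delta s/m.
$$
Thus $\mathcal{E}$ is semistable.

Let $\mathcal{L}$ be the line bundle associated with $L$ times the divisor of poles of $Z$ on $\mathcal{C}$. By Lemma 2(ii) the bundle $\Sym^N\mathcal{E}\otimes\mathcal{L}$ is semistable of slope $\delta(L-2wN/m)\geq\delta c_0$. We take $c_0$ larger than twice the genus of $\mathcal{C}$, so that the first cohomology group of this bundle vanishes by Lemma 2(iii).

Now let $F_1$ and $F_z$ be forms of degree $N$ with coefficients in $\mathbb{C}[Z]$ which have prescribed jets at $(1,\one)$ and $(z,x)$ respectively. By the vanishing just established there is a global section $F$ of $\Sym^N\mathcal{F}\otimes\mathcal{L}$ such that, for $\xi=1$ and $\xi=z$, the difference $F-F_\xi$ lies in $\Sym^N\mathcal{E}$ at every point above $\xi$. On averaging over $\Gamma$ we may suppose that $F$ has coefficients in $\mathbb{C}(Z)$. The condition that $F$ be a global section then says that it is a combination of monomials $Z^\ell X^\nu$ with weight in $[0,L]$. By \eqref{eq7} the coefficient of $Y^\mu$ in $F-F_\xi$ vanishes to order at least $w\mu_1$ at $Z=\xi$. Hence $F$ has the prescribed jets.
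\end{proof}

\section{Estimates for interpolation determinants}

Let $\mathcal{M}$ be a set of $2R$ monomials $Z^\ell X^\nu$ with $\nu$ in $\mathcal{I}$. We denote by $\Delta(z,x)$ the determinant with one column for each element of $\mathcal{M}$, formed from its jet at $(1,\one)$ followed by its jet at $(z,x)$. We begin with an estimate for $\Delta(z,x)$ when the two points are close with respect to a non-archimedean absolute value.

\begin{lem}\label{lem4}
Let $|\ |$ be a non-archimedean absolute value on $\mathbb{F}$ and let $t>0$ and $\sigma\geq0$. Suppose that $|z-1|\leq e^{-t}$, that $x_1=1$, and that $|x_i|=1$ and $|x_i-1|\leq e^{-\sigma}$ for all $i$. Then, uniformly in $\mathcal{M}$,
$$
\log|\Delta(z,x)|\leq-\kappa\left(w^2t+w\sigma-\frac{\sigma^2}{4t}\right)+O(TN).
$$
\end{lem}

\begin{proof}
Let $\fo$ be the valuation ring. Write $x=\one+\epsilon y$, where $|\epsilon|\leq e^{-\sigma}$, $y$ lies in $\fo^m$, $y_1=0$ and some coordinate of $y$ is a unit. Complete $\one,y$ to a basis of $\fo^m$ and let $Y_1,\dots,Y_m$ be the dual basis. It is adapted to $\one$, and the basis $Y_1,Y_2-\epsilon Y_1,Y_3,\dots,Y_m$ is adapted to $x$. We may use these bases in place of the standard ones without changing $|\Delta(z,x)|$, since the numbers $\gamma$ and $\gamma_0$ of Lemma 1 are units. Put $U=Z-1$ and $\tau=z-1$. As $z$ is a unit we may also expand at $(z,x)$ in powers of $U-\tau$ rather than of $Z/z-1$.

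The jets of a form depend only on its residue modulo $(Z-1)^N(Z-z)^N$, and $Z$ is invertible in $\fo[Z]$ modulo this polynomial. Thus each element of $\mathcal{M}$ has the same jets as some combination, with coefficients in $\fo$, of the monomials $U^aY^\nu$ with $a\geq0$ and $\nu$ in $\mathcal{I}$. By multilinearity it suffices to estimate the determinant formed from $2R$ distinct monomials $U^aY^\nu$.

Consider the entry in the column $(a,\nu)$ and the row $(r,\mu)$. In the first block of rows it is $1$ if $(a,\nu)=(r,\mu)$ and $0$ otherwise. In the second block it is
$$
\binom{a}{r}\binom{\nu_2}{\mu_2}\tau^{a-r}\epsilon^{\nu_2-\mu_2}
$$
if $a\geq r$, $\nu_2\geq\mu_2$ and $\nu_i=\mu_i$ for $i\geq3$, and it is $0$ otherwise. In either block a non-zero entry has $\nu_1+\nu_2=\mu_1+\mu_2$. Hence, if we put
$$
\psi(\nu)=tw(\nu_1+\nu_2)+\tfrac12\sigma(\nu_1-\nu_2),
$$
the logarithm of its absolute value is at most
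$$
-t(a-r)-\sigma(\nu_2-\mu_2)=(\psi(\nu)-ta)-(\psi(\mu)-tr).
$$
The logarithm of the absolute value of the determinant is therefore at most
\begin{equation}\label{eq8}
\sum_{\text{columns}}(\psi(\nu)-ta)-2\sum_{(r,\mu)\in\mathcal{R}}(\psi(\mu)-tr).
\end{equation}

The columns are distinct, so the first sum does not exceed the sum of all the positive numbers $\psi(\nu)-ta$ with $\nu$ in $\mathcal{I}$ and $a\geq0$. By \eqref{eq3} this is at most
$$
\sum_{\nu\in\mathcal{I}}\left(\frac{\psi(\nu)^2}{2t}+O(N)\right)=\kappa\left(3w^2t+\frac{\sigma^2}{4t}\right)+O(TN).
$$
On the other hand, by \eqref{eq5},
$$
\sum_{(r,\mu)\in\mathcal{R}}(\psi(\mu)-tr)=\kappa\left(2w^2t+\tfrac12w\sigma\right)+O(TN).
$$
The lemma follows on inserting these estimates in \eqref{eq8}.
\end{proof}

Let $K$ be a number field of degree $d$ with ring of integers $\mathcal{O}_K$, and write $\Nm$ for the norm of an ideal. We let $v$ run over the $d$ embeddings of $K$ in $\mathbb{C}$ and over the prime ideals $\fp$ of $\mathcal{O}_K$. We put $|y|_v=|v(y)|$ in the first case and $|y|_\fp=(\Nm\fp)^{-\ord_\fp y}$ in the second. Let $h(y)$ be the absolute logarithmic height of $y$. For non-zero $y$ in $K$,
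\begin{equation}\label{eq9}
\sum_v\log|y|_v=0\qquad\text{and}\qquad\sum_v\log\max(1,|y|_v)=d\,h(y).
\end{equation}

\begin{lem}\label{lem5}
Suppose that \eqref{eq2} holds. Let $z,x_1,\dots,x_m$ be non-zero elements of $K$ with $z\neq1$ and put
$$
M_v=\max_{1\leq i\leq m}|x_i|_v\,|z|_v^{-\lambda_i}.
$$
Let $\fp$ be a prime ideal of $\mathcal{O}_K$ and let $t$ and $\sigma$ be positive numbers such that $|z-1|_\fp\leq e^{-t}$ and $|x_i/x_1-1|_\fp\leq e^{-\sigma}$ for all $i$. Then
\begin{equation}\label{eq10}
\sigma\leq\frac{\sigma^2}{4wt}+\sum_v\log M_v+d\left(\frac{w\,h(z)}{m}+\log m+5\right).
\end{equation}
\end{lem}

\begin{proof}
The right-hand side of \eqref{eq10} decreases as $t$ increases, so we may suppose that $|z-1|_\fp=e^{-t}$. Regard $K$ as a subfield of $\mathbb{C}$. By Lemma 3 there is a set $\mathcal{M}$ of $2R$ monomials with weights in $[0,L]$ for which $\Delta(z,x)\neq0$. Here $L=2wN/m+O(1)$.

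For a subset $\mathcal{B}$ of $\mathcal{M}$ with $R$ elements let $[\mathcal{B}]$ be the determinant of the jets at $(1,\one)$ of the elements of $\mathcal{B}$. It is an integer. By \eqref{eq6} and Laplace's expansion, $\Delta(z,x)$ is the value at $(z,x)$ of
\begin{equation}\label{eq11}
\Delta(Z,X)=\sum_{\mathcal{B}}\pm[\mathcal{M}\setminus\mathcal{B}]\,[\mathcal{B}]\prod_{Z^\ell X^\nu\in\mathcal{B}}Z^\ell X^\nu .
\end{equation}
This is a form of degree $RN$ in $X_1,\dots,X_m$ with coefficients in $\mathbb{Z}[Z,Z^{-1}]$. We shall remove two large factors from it, estimate the weights and coefficients of the quotient, and then apply the product formula.

Suppose that $[\mathcal{B}]\neq0$. Some term in the expansion of this determinant is non-zero, and so by \eqref{eq6} the sum of $\nu_i$ over $\mathcal{B}$ is at least $E_i=E_2$ for $i\geq2$. By Lemma 1 the determinant remains non-zero if we interchange the roles of $X_1$ and $X_2$ in the standard basis. Hence the same is true for $i=1$. Thus $\Delta(Z,X)$ is divisible by $(X_1\cdots X_m)^{E_2}$.

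Next we apply Lemma 4 with $z,x_2,\dots,x_m$ replaced by independent indeterminates over $\mathbb{Q}$, with the absolute value defined by the order of vanishing at $z=1$, and with $t=1$ and $\sigma=0$. We find that $\Delta(Z,X)$ is divisible by $(Z-1)^E$ for an integer $E$ with
\begin{equation}\label{eq12}
E=w^2\kappa+O(TN).
\end{equation}
Put
$$
\Psi(Z,X)=\frac{\Delta(Z,X)}{(Z-1)^E(X_1\cdots X_m)^{E_2}}.
$$
By \eqref{eq4}, $\Psi$ is a form of degree $D$ with coefficients in $\mathbb{Z}[Z,Z^{-1}]$, and $\Psi(z,x)\neq0$.

We now estimate the weights of its monomials. Suppose that $\mathcal{B}$ contains $n_\nu$ monomials with a given $\nu$. Their weights lie in $[0,L]$ and differ by non-zero integers, so the sum of these weights lies between $\binom{n_\nu}{2}$ and $Ln_\nu-\binom{n_\nu}{2}$. Further $\sum n_\nu=R$, and so $\sum n_\nu^2\geq R^2/T$. Hence, by \eqref{eq5}, the weights of the monomials in \eqref{eq11} lie in an interval of length
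$$
LR-\frac{R^2}{T}+R=\frac{w^2TN^2}{m^2}+O(TN)=w^2\kappa\left(1+\frac1m\right)+O(TN).
$$
Division by a monomial shifts all weights equally. Division by $(Z-1)^E$ preserves the least weight and lowers the greatest by $E$. Thus, by \eqref{eq12}, the weights of the monomials of $\Psi$ lie in an interval $[J_0,J_0+J]$ with
\begin{equation}\label{eq13}
J=\frac{w^2\kappa}{m}+O(TN)=\frac{wD}{m}+O(TN).
\end{equation}

We turn to the coefficients. Let $Y'$ be a real orthonormal basis of linear forms with $Y'_1=(X_1+\cdots+X_m)/\sqrt m$. It is adapted to $\one$. By Lemma 1, with $\gamma=\sqrt m$ and $\gamma_0=\pm1$, the integer $[\mathcal{B}]$ is $\pm m^{D/2}$ times the determinant of the jets with respect to $Y'$. For a real form $F=\sum c_\nu X^\nu$ of degree $N$ the quantity $\sum\nu!\,c_\nu^2$ equals $F(\partial/\partial X)F$, and so it is invariant under orthogonal substitutions. It follows that the coefficient of $(Y')^\mu$ in $X^\nu$ is at most $(\nu!/\mu!)^{1/2}$ in absolute value. Further, if $N$ is large then $|\ell|\leq N$ for every $Z^\ell X^\nu$ in $\mathcal{M}$, and so for $r\leq N$
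$$
\left|\binom{\ell}{r}\right|\leq\frac{(2N)^r}{r!}\leq\left(\frac mw\right)^re^{2wN/m}.
$$
Write $\|\ \|_1$ for the sum of the absolute values of the coefficients of a polynomial. We deduce from \eqref{eq11} that
\begin{equation}\label{eq14}
\begin{split}
\log\|\Delta\|_1\leq\log(2R)!+D\log m&+\Biggl(\frac12\sum_{\mathcal{M}}\log\nu!-\sum_{\mathcal{R}}\log\mu!\Biggr)\\
&+2\sum_{\mathcal{R}}\left(r\log\frac mw+\frac{2wN}{m}\right).
\end{split}
\end{equation}

The first term on the right is $O(TN\log N)$. Each $\nu$ occurs at most $L+1$ times in $\mathcal{M}$, while by symmetry
$$
\sum_{\mathcal{R}}\log\mu!\geq\sum_{\mu\in\mathcal{I}}w\mu_1\log\mu!=\frac{wN}{m}\sum_{\mu\in\mathcal{I}}\log\mu!\,.
$$
Since $(L+1)/2=wN/m+O(1)$, the third term in \eqref{eq14} is also at most $O(TN\log N)$. By \eqref{eq5} the last term is
$$
D\left(2w\log\frac mw+4w\left(1+\frac1m\right)\right)+O(TN).
$$
As $w\leq1/m\leq1/2$, the factor multiplying $D$ is at most $4w\log(1/w)+3$, which is less than $4.5$.

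The coefficient of a monomial $X^\nu$ in $\Psi$ is a power of $Z$ times a polynomial of degree at most $J$. This polynomial has the same Mahler measure as the corresponding coefficient of $\Delta$. For a polynomial $f$ of degree at most $J$ the Mahler measure lies between $2^{-J}\|f\|_1$ and $\|f\|_1$. Hence $\|\Psi\|_1\leq2^J\|\Delta\|_1$. Since $w/m\leq1/4$ and $TN\log N=o(D)$ we conclude from \eqref{eq13} and \eqref{eq14} that, for large $N$,
\begin{equation}\label{eq15}
\log\|\Psi\|_1\leq D(\log m+5).
\end{equation}

Let $Z^\ell X^\nu$ be a monomial of $\Psi$ and let $\omega$ be its weight. Then for every $v$
\begin{equation}\label{eq16}
|z^\ell x^\nu|_v=|z|_v^{\omega}\prod_{i=1}^m\bigl(|x_i|_v|z|_v^{-\lambda_i}\bigr)^{\nu_i}\leq|z|_v^{J_0}\max(1,|z|_v)^JM_v^D .
\end{equation}
Thus $|\Psi(z,x)|_v$ is at most the right-hand side of \eqref{eq16}, multiplied by $\|\Psi\|_1$ when $v$ is an embedding. At $\fp$ we can do better. There $|z|_\fp=1$ and $|x_i|_\fp=M_\fp$ for all $i$. We apply Lemma 4 to the point $x/x_1$ and use homogeneity, \eqref{eq5} and \eqref{eq12} to obtain
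\begin{equation}\label{eq17}
\log|\Psi(z,x)|_\fp\leq D\log M_\fp-D\left(\sigma-\frac{\sigma^2}{4wt}\right)+O(TN).
\end{equation}
Since $\Psi(z,x)\neq0$ it follows from \eqref{eq9}, \eqref{eq15}, \eqref{eq16} and \eqref{eq17} that
$$
0\leq-D\left(\sigma-\frac{\sigma^2}{4wt}\right)+D\sum_v\log M_v+dJh(z)+dD(\log m+5)+O(TN).
$$
We divide by $D$, use \eqref{eq13} and let $N$ tend to infinity. This gives \eqref{eq10}.
\end{proof}

\section{Further preliminaries}

The following lemma is the common source of our theorems. It does not involve the norms of the prime ideals except through their logarithms.

\begin{lem}\label{lem6}
Let $K$ be a number field of degree $d$. There is a number $C$, effectively computable in terms of $d$ and the discriminant of $K$, with the following property. Let $\alpha_1,\dots,\alpha_k$ be non-zero elements of $K$, let $b_1,\dots,b_k$ be integers and suppose that $z=\alpha_1^{b_1}\cdots\alpha_k^{b_k}$ is not $1$. Let $\fa$ be a non-zero proper ideal of $\mathcal{O}_K$ such that for every prime ideal $\fp$ dividing $\fa$
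$$
\ord_\fp(z-1)\geq\ord_\fp\fa\qquad\text{and}\qquad\ord_\fp\alpha_1=\cdots=\ord_\fp\alpha_k=0.
$$
Let $\fr$ be the product of these prime ideals. Put $h_i=\max(h(\alpha_i),1/2)$ and $H=\max(h(z),|b_1|)$. Then
$$
|b_1|\leq C^k\,h_2\cdots h_k\left(\frac{H\log\Nm\fr}{\log\Nm\fa}\right)^{2d+2}.
$$
\end{lem}

\begin{proof}
In this proof $c_1$ and $c_2$ are positive numbers which can be computed from $d$ and the discriminant of $K$. Put $B=|b_1|$. We may suppose that $B\geq1$, so that $H\geq1$. Put
$$
A=\log\Nm\fa,\qquad W=\log\Nm\fr,\qquad S=HW/A.
$$
By \eqref{eq9} we have $A\leq d\,h(z-1)\leq2dH$. Since $W\geq\log2$,
\begin{equation}\label{eq18}
W\leq2dS\qquad\text{and}\qquad S\geq1/(3d).
\end{equation}
Put
$$
m=\lceil c_1k^2S^2\rceil,\qquad\Lambda=d(\log m+k+7),\qquad w=\frac{m}{2\lceil H\rceil}.
$$
We have $S\leq k^{-1}(m/c_1)^{1/2}$ and, by \eqref{eq18}, $k\leq3d(m/c_1)^{1/2}$. Also $\Lambda^2/k\leq2d^2((\log m+7)^2+k)$. We may therefore choose $c_1$ so large that $c_1k^2S^2\geq2$ and
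\begin{equation}\label{eq19}
4dS^2+3S\Lambda^2\leq m.
\end{equation}

We first choose a prime ideal. At most $W/\log2$ prime ideals divide $\fa$, and so, by \eqref{eq18} and \eqref{eq19},
$$
\sum_{\fp\mid\fa}(\log\Nm\fp+\Lambda)^2\leq2W^2+3W\Lambda^2=\frac AH\,(2SW+3S\Lambda^2)\leq\frac{Am}{H}.
$$
The numbers $\ord_\fp\fa\,\log\Nm\fp$ have sum $A$. Thus there is a prime ideal $\fp$ dividing $\fa$ such that, with $t=\ord_\fp\fa\,\log\Nm\fp$,
\begin{equation}\label{eq20}
(\log\Nm\fp+\Lambda)^2\leq tm/H\leq4wt.
\end{equation}
Let $s$ be the least integer with $s\log\Nm\fp\geq\Lambda$ and define $\Theta\geq1$ by
\begin{equation}\label{eq21}
\Theta^d=e^{-\Lambda}\,\Nm\fp^s.
\end{equation}
Let $\mathcal{S}$ be the set of non-zero elements of $\mathcal{O}_K$ all of whose conjugates are at most $\Theta$ in absolute value. It contains $1$ and, by Minkowski's theorem, $\mathcal{O}_K$ contains $d$ linearly independent elements whose conjugates are bounded in terms of $d$ and the discriminant. Hence $|\mathcal{S}|\geq c_2\Theta^d$, where we may take $c_2\leq1$.

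We shall prove that
\begin{equation}\label{eq22}
B\leq c_2^{-1}(2h_2)\cdots(2h_k)\,m\,e^{\Lambda}.
\end{equation}
The lemma follows from this, because $me^\Lambda=e^{d(k+7)}m^{d+1}$ and $m\leq2c_1k^2S^2$. Suppose that \eqref{eq22} is false. Then $H\geq B>m^2$, and so $w\leq1/m$.

For real numbers $\theta_2,\dots,\theta_k$ in $[0,1]$ consider the integers $r$ with $0\leq r<B$ and
$$
\|rb_i/B-\theta_i\|\leq1/(4h_i)\qquad\text{for } i=2,\dots,k.
$$
The mean value of the number of such $r$ is $B/((2h_2)\cdots(2h_k))$. We may therefore fix $\theta_2,\dots,\theta_k$ so that there are more than $me^\Lambda/c_2$ of them. For each one put $f_1=rb_1/B$, which is an integer, choose integers $f_2,\dots,f_k$ with $|rb_i/B-\theta_i-f_i|\leq1/(4h_i)$, and put
$$
y_r=\alpha_1^{f_1}\cdots\alpha_k^{f_k}.
$$
Then $\ord_\fp y_r=0$ and for every $v$
\begin{equation}\label{eq23}
\log|y_r|_v-\frac rB\log|z|_v\leq\eta_v,\qquad\text{where}\quad
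\eta_v=\sum_{i=2}^k\left(\frac{\bigl|\log|\alpha_i|_v\bigr|}{4h_i}-\theta_i\log|\alpha_i|_v\right).
\end{equation}
The numbers $\eta_v$ do not depend on $r$ and, by \eqref{eq9},
\begin{equation}\label{eq24}
\sum_v\eta_v\leq dk/2.
\end{equation}

By \eqref{eq21} there are more than $m\,\Nm\fp^s$ pairs $(r,\rho)$ with $r$ as above and $\rho$ in $\mathcal{S}$. Thus we can find $m$ distinct pairs $(r_i,\rho_i)$ for which the numbers
$$
x_i=\rho_iy_{r_i},\qquad i=1,\dots,m,
$$
are congruent to one another modulo $\fp^s$. Since $(2\Theta)^d<\Nm\fp^s$, the ideal $\fp^s$ contains no element of $\mathcal{S}$ and no non-zero difference of two elements of $\mathcal{S}$. It follows that $r_1,\dots,r_m$ are distinct and that $x_1,\dots,x_m$ all have the same order $j$ at $\fp$, with $0\leq j<s$.

Put $\lambda_i=r_i/B$. For $i\neq i'$ we have $\|\lambda_i-\lambda_{i'}\|\geq1/B\geq1/\lceil H\rceil=2w/m$, so \eqref{eq2} holds. Put $\sigma=(s-j)\log\Nm\fp$. Then $|x_i/x_1-1|_\fp\leq e^{-\sigma}$ and $|z-1|_\fp\leq e^{-t}$, and we may apply Lemma 5. By the choice of $s$ we have $\sigma\leq\log\Nm\fp+\Lambda$, so $\sigma^2/(4wt)\leq1$ by \eqref{eq20}. Also $wh(z)/m\leq1/2$. The $\rho_i$ are algebraic integers of order $j$ at $\fp$ with conjugates at most $\Theta$ in absolute value. Hence, by \eqref{eq21}, \eqref{eq23} and \eqref{eq24},
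$$
\sum_v\log M_v\leq\frac{dk}{2}+d\log\Theta-j\log\Nm\fp=\frac{dk}{2}+\sigma-\Lambda.
$$
Now \eqref{eq10} gives
$$
\Lambda\leq1+\frac{dk}{2}+d\left(\log m+\frac{11}{2}\right),
$$
which contradicts the definition of $\Lambda$. This proves \eqref{eq22}.
\end{proof}

We shall also need to know that the terms of our sequences are large. Both of the following results rest on estimates for linear forms in logarithms.

\begin{lem}\label{lem7}
Let $\alpha$ and $\beta$ be as in Theorem 1, with $|\alpha|\geq|\beta|$. Then $h(\alpha/\beta)\leq\log|\alpha|$. Further there are effectively computable absolute constants $c>0$ and $c'$ such that $\log|\alpha|\geq c$ and, for $n>c'$,
$$
\log|\tilde u_n|\geq\frac n2\log|\alpha|\qquad\text{and}\qquad\log|\Phi_n(\alpha,\beta)|\geq\frac{\varphi(n)}{2}\log|\alpha|.
$$
\end{lem}

\begin{proof}
See \S2 and \S4 of \cite{St2}. The estimate for $\tilde u_n$ follows from the inequality $\log|\alpha^n-\beta^n|\geq(n-c''\log(n+1))\log|\alpha|$ given there, where $c''$ is absolute, since $|\tilde u_n|\geq|\alpha^n-\beta^n|/(2|\alpha|^2)$.
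\end{proof}

\begin{lem}\label{lem8}
Let $\alpha_1$ and $\alpha_2$ be non-zero elements of a number field $K$ and let $v$ be an embedding or a prime ideal. There is a number $c$, effectively computable in terms of $K$, $\alpha_1$, $\alpha_2$ and $v$, such that if $n\geq2$ and $\alpha_1^n\alpha_2\neq1$ then $|\alpha_1^n\alpha_2-1|_v\geq n^{-c}$.
\end{lem}

\begin{proof}
This follows from \cite{BW} for embeddings and from \cite{Yu} for prime ideals.
\end{proof}

\section{Proof of Theorem 1}

We write $c_1,c_2,c_3$ for positive numbers which can be computed from the discriminant of $K=\mathbb{Q}(\alpha/\beta)$. We may suppose that $|\alpha|\geq|\beta|$ and that $n$ is larger than $2$ and than the number $c'$ of Lemma 7. Let $A$ be either $\tilde u_n$ or $\Phi_n(\alpha,\beta)$. Then $A$ is an integer with $|A|>1$ which divides $\alpha^n-\beta^n$ in the ring of algebraic integers.

A prime ideal of $\mathbb{Q}(\alpha,\beta)$ which divides $A$ and one of $\alpha$ and $\beta$ must divide both of them, and hence it divides the coprime integers $(\alpha+\beta)^2$ and $\alpha\beta$. There is therefore no such prime ideal. Accordingly the hypotheses of Lemma 6 are satisfied with $k=1$, $\alpha_1=\alpha/\beta$, $b_1=n$ and $\fa=A\mathcal{O}_K$. We have $\log\Nm\fa=d\log|A|$ and $\log\Nm\fr\leq d\log Q(A)$, and by Lemma 7, $H\leq c_1n\log|\alpha|$. Thus
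$$
n\leq c_2\left(\frac{n\log|\alpha|\,\log Q(A)}{\log|A|}\right)^{2d+2},
$$
and so
$$
\log Q(A)>c_3\,\frac{\log|A|}{n\log|\alpha|}\,n^{1/(2d+2)}.
$$
Both assertions now follow from Lemma 7.

\section{Proof of Theorem 2}

We write $c_1,c_2,\dots$ for positive numbers which can be computed from the sequence. Put $K=\mathbb{Q}(\alpha)$, which has degree $d\leq2$, and put
$$
\alpha_1=\alpha/\beta,\qquad\alpha_2=-a/b,\qquad z=\alpha_1^n\alpha_2.
$$
Then
\begin{equation}\label{eq25}
u_n=-b\beta^n(z-1).
\end{equation}
Since $\alpha_1$ is not a root of unity, for $n>c_1$ we have $c_2n\leq h(z)\leq c_3n$, and in particular $z\neq1$.

Let $\Sigma$ consist of the embeddings of $K$ and of the prime ideals at which one of $a$, $b$, $\alpha$ and $\beta$ is not a unit. Let $\fa$ be the product of $\fp^{\ord_\fp(z-1)}$ over the prime ideals $\fp$ outside $\Sigma$. By \eqref{eq9} and Lemma 8, for $n>c_4$,
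$$
\log\Nm\fa=d\,h(z-1)-\sum_{v\in\Sigma}\log\max(1,|z-1|_v^{-1})\geq c_5n.
$$
By \eqref{eq25} the ideal $\fa$ divides $u_n$, and so $\log\Nm\fr\leq d\log Q(u_n)$. Lemma 6, with $k=2$, $b_1=n$ and $b_2=1$, now gives
$$
n\leq c_6(\log Q(u_n))^{2d+2}.
$$
Since $2d+2\leq6$ the theorem follows.

\section{Proof of Theorem 3}

We write $c_1$ for an effectively computable absolute constant. By taking $C_5$ large enough we may suppose that $ab>1$ and we may discard any $x_i$ which is not used in the factorizations of $a$ and $b$. Each $x_i$ then divides exactly one of $a$ and $b$ and is coprime to $c$. Put
$$
z=-a/b=x_1^{b_1}\cdots x_k^{b_k}\cdot(-1),
$$
where the integers $b_i$ satisfy
\begin{equation}\label{eq26}
|b_1|\log x_1+\cdots+|b_k|\log x_k=\log ab.
\end{equation}
Since $z-1=-c/b$ we may apply Lemma 6 with $K=\mathbb{Q}$, with the $k+1$ numbers $x_1,\dots,x_k,-1$ and with $\fa=c\mathbb{Z}$. We have $h(z)\leq\log c$ and $|b_1|\leq\log c/\log2$, so $H\leq2\log c$. Further $h_i=\log x_i$ for $i\leq k$. Therefore
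$$
|b_1|\log x_1\leq c_1^k\,\log x_1\cdots\log x_k\,(\log Q(c))^4 .
$$
By symmetry the same bound holds for each of the numbers $|b_i|\log x_i$. Since $c\leq2ab\leq(ab)^2$, the theorem follows from \eqref{eq26}.

\end{document}
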